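\documentclass[11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sur}{Sur}
\DeclareMathOperator{\Hur}{Hur}
\DeclareMathOperator{\CHur}{CHur}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\PConf}{PConf}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fb}{\overline{\F}_q}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\new}{\mathrm{new}}

\title{Hurwitz spaces, hook representations, and tame pro-$p$ Galois groups}
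\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Boston and Ellenberg predicted how often a finite $p$-group $\Gamma$ is the Galois group of the maximal pro-$p$ extension of $\Q$ unramified outside $g$ random primes. We prove their prediction over $\F_q(t)$ for every $q>|\Gamma|^2$ prime to $p$. Here $q$ is fixed, and the degrees of the primes tend to infinity at arbitrary relative rates. We also prove the quantitative Boston-Markin conjecture over $\F_q(t)$, as formulated by Shusterman, for every finite group $G$ and every sufficiently large $q$ prime to $|G|$.

Both results come from an estimate for the hook representations in the homology of ordered Hurwitz spaces. We combine the stability theorems of Landesman-Levy with a degeneration modulo $p$, which makes the bound on $q$ for $p$-groups independent of the stable range.
\end{abstract}

\maketitle

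\section{Introduction}\label{section:introduction}
Let $S=\{\ell_1,\ldots,\ell_g\}$ be a set of primes congruent to 1 modulo $p$. A longstanding problem is to describe the Galois group $G_S(p)$ of the maximal pro-$p$ extension of $\Q$ unramified outside $S\cup\{\infty\}$. Its abelianization is $\prod_i\Z_p/(\ell_i-1)$. It is generated by inertia elements $x_1,\ldots,x_g$, and Frobenius at $\ell_i$ conjugates $x_i$ to $x_i^{\ell_i}$. However, no general way to express the Frobenius elements in terms of the $x_i$ is known.

Boston-Ellenberg \cite{BE} proposed a statistical answer. Call a finite $p$-group $\Gamma$ \emph{balanced} if it has a pro-$p$ presentation with as many relations as generators, or equivalently if $H_2(\Gamma,\Z)=0$. Let $S$ vary while the closed subgroup $Z_i\subset\Z_p^\times$ generated by each $\ell_i$ stays fixed. Their prediction is that a balanced group $\Gamma$ with the correct abelianization is isomorphic to $G_S(p)$ with probability
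$$\frac{A_Z(\Gamma)}{|\Aut\Gamma|}.$$
For odd $p$, the number $A_Z(\Gamma)$ counts tuples of conjugacy classes $(c_1,\ldots,c_g)$ that generate $\Gamma$ and satisfy $c_i^z=c_i$ for $z\in Z_i$. For $p=2$, one also records an involution, which stands for complex conjugation.

The first goal of this paper is to prove this prediction over $\F_q(t)$. Doing so requires counting $G$-extensions ramified at exactly $g$ primes. For an arbitrary finite group $G$, such counts are the subject of a conjecture of Boston-Markin \cite{BM}, and our second goal is to prove its function field version for large $q$.

\subsection{Main results}\label{section:main_results}
Let $K=\F_q(t)$. For $n=(n_1,\ldots,n_g)$, let $\mathcal{P}_n$ be the set of tuples $S=(P_1,\ldots,P_g)$ of distinct monic irreducible polynomials with $\deg P_i=n_i$, equipped with the uniform measure. We fix $q$ and $g$ and let $n_{\min}=\min_in_i$ tend to infinity.

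Let $K_S$ be the union of the finite Galois extensions of $K$ that have degree prime to $q$, are unramified outside $S\cup\{\infty\}$, and lie in $\F_q((t^{-1/(q-1)}))$. This last field takes the place of $\mathbb{C}$ and excludes constant extensions. Let $G_S=\mathrm{Gal}(K_S/K)$. From now on, $G_S(p)$ denotes the maximal pro-$p$ quotient of this group.

\subsubsection{Arithmetic statistics}
For a finite $p$-group $\Gamma$, let $A_n(\Gamma)$ be the number of tuples $(c_1,\ldots,c_g,\iota)$, where the $c_i$ are conjugacy classes generating $\Gamma$ and $\iota$ is an element of $\Gamma$, such that
$$c_i^{q^{n_i}}=c_i,\qquad \iota^{q-1}=1,\qquad \iota=\prod_ic_i^{(q^{n_i}-1)/(q-1)}\ \text{ in }\Gamma^{\ab}.$$

\begin{theorem}[Section \ref{section:be}]\label{theorem:be}
Let $\Gamma$ be a balanced finite $p$-group, and let $q>|\Gamma|^2$ be a prime power prime to $p$. Let $n$ range over tuples such that $p\mid q^{n_i}-1$ for all $i$ and $\Gamma^{\ab}\cong\prod_i\Z_p/(q^{n_i}-1)$. Then for some $\delta>0$,
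$$\Prob_{S\in\mathcal{P}_n}\big(G_S(p)\cong\Gamma\big)=\frac{A_n(\Gamma)}{|\Aut\Gamma|}+O(e^{-\delta n_{\min}}).$$
\end{theorem}

The field $K$ has the same $p$-power roots of unity as $\Q$ in two cases. If $p\nmid q-1$, then $\iota=1$ and $A_n(\Gamma)=A_Z(\Gamma)$, where $Z_i$ is generated by $q^{n_i}$. If $p=2$ and $q\equiv3\pmod4$, then $\iota$ is an involution. In the remaining cases, the theorem shows how extra roots of unity change the formula.

We can also compare $G_S(p)$, finite or not, with a random presentation of the kind considered in \cite{BE}. Let $F_g$ be the free pro-$p$ group on $x_1,\ldots,x_g$, choose $a_1,\ldots,a_g\in F_g$ independently according to Haar measure, and form the pro-$p$ group
$$\mathcal{G}_n=\big\langle x_1,\ldots,x_g\ \big|\ a_i^{-1}x_ia_i=x_i^{q^{n_i}}\text{ for all }i\big\rangle.$$
Write $Q_k(H)$ for the maximal quotient of $H$ of $p$-class at most $k$.

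\begin{theorem}[Section \ref{section:be}]\label{theorem:model}
Suppose $p\nmid q(q-1)$ and $q>|Q_k(F_g)|^2$. Then for some $\delta>0$, the distributions of $Q_k(G_S(p))$ and $Q_k(\mathcal{G}_n)$ differ by $O(e^{-\delta n_{\min}})$ in total variation.
\end{theorem}

Now let $G$ be any finite group. Let $c_1,\ldots,c_g$ be distinct nontrivial conjugacy classes that generate $G$, each closed under invertible powers. Let $\mathcal{E}(n)$ be the set of $G$-extensions of $K$ that are split completely at $\infty$, have all their inertia types among the $c_i$, and whose ramified primes of type $c_i$ have total degree $n_i$.

\begin{theorem}[Section \ref{section:bm}]\label{theorem:bm}
Suppose $q$ is prime to $|G|$ and sufficiently large in terms of $G$. As $n_{\min}\to\infty$ through tuples with $\mathcal{E}(n)\neq\emptyset$, the proportion of extensions in $\mathcal{E}(n)$ ramified at exactly $g$ primes is asymptotic to
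$$\frac{1}{n_1\cdots n_g}\prod_P\left(1+\frac{g}{|P|}\right)^{-1}\left(1-\frac{1}{|P|}\right)^{-g}.$$
\end{theorem}

When $g$ is minimal, this is the Boston-Markin asymptotic conjectured in \cite[Conjecture 1.9]{Shu}, for large $q$. The constant left unspecified there is $\prod_P(1+1/|P|)^g(1+g/|P|)^{-1}$.

\subsubsection{Topology}
Let $C_1,\ldots,C_r$ be conjugacy classes generating $G$, with repetitions allowed. For $m=(m_1,\ldots,m_r)$, let $X_m$ be the space of marked connected $G$-covers of the disc with ordered branch points, of which the first $m_1$ have monodromy in $C_1$, the next $m_2$ have monodromy in $C_2$, and so on. The group $\bS_m=\prod_k\bS_{m_k}$ acts on
$$H_j^{\new}(X_m)=\ker\Big(H_j(X_m,\Q)\to H_0(X_m,\Q)\otimes H_j(\PConf_{|m|},\Q)\Big).$$
A \emph{hook representation} of $\bS_m$ is an irreducible representation indexed by partitions of the form $(m_k-b_k,1^{b_k})$. Let $\beta_j(m)$ be the total multiplicity of hook representations in $H_j^{\new}(X_m)$.

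\begin{theorem}[Propositions \ref{proposition:vanishing} and \ref{proposition:growth}]\label{theorem:hooks}
There are constants $I,J,A,B$, independent of $j$ and $m$, such that:
\begin{enumerate}[(a)]
\item $\beta_j(m)=0$ if $\min_km_k>Ij+J$.
\item $\beta_j(m)\le AB^j$.
\end{enumerate}
If $G$ is a $p$-group, we may take for $B$ any number larger than $2\sum_k|C_k|$.
\end{theorem}

Hook representations detect irreducible polynomials, so the error terms in our counts are bounded by $\sum_j\beta_j(m)q^{-j/2}$. Part (b) makes this series converge uniformly once $q>B^2$, and part (a) then makes it tend to 0. For $p$-groups, the slope $I$ therefore affects only the exponent $\delta$.

\subsection{Relation to previous work}\label{section:previous}
Shusterman \cite{Shu} proved the analogue of Theorem \ref{theorem:bm} with $n$ fixed and $q\to\infty$. The work closest to ours is that of Ellenberg-Shusterman \cite{ES}. For fixed large $q$, they count $G$-extensions ramified at a single place and compute averages of other arithmetic functions of the conductor. A noncyclic $p$-group is never generated by one conjugacy class, so the Boston-Ellenberg problem needs several primes. It also needs inertia classes that are moved by Frobenius.

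Like \cite{ES}, we follow the strategy of Ellenberg-Venkatesh-Westerland \cite{EVW} and depend on the theorems of Landesman-Levy \cite{LL2}, which are our deepest input. Representation stability for Hurwitz spaces is studied in \cite{LL3}. Several smaller ingredients also have precedents. Exterior powers are used to detect primes in \cite{Saw,ES}. Lemma \ref{lemma:monodromy} and the device of duplicating a rack come from \cite{Shu}, and Lemma \ref{lemma:stability}(b) is a vanishing statement of the type proved in \cite{ES}. Reducing a braiding modulo $p$ and filtering by the augmentation ideal is a technique of Heckenberger-Meir-Vendramin \cite{HMV}, who apply it to Nichols algebras.

What we add is the count for any number of primes of unrelated degrees, the explicit range of $q$ for $p$-groups, and the resulting distribution of $G_S(p)$.

\subsection{Further questions}\label{section:questions}
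For a given $q$, Theorem \ref{theorem:be} covers only finitely many groups $\Gamma$. Treating all $\Gamma$ over one field would require information about Frobenius on the unstable cohomology beyond Deligne's bound, and we do not have such information. We prove nothing about the original prediction over $\Q$. It would also be interesting to have a bound of the form $B=O(\sum_k|C_k|)$ in Theorem \ref{theorem:hooks} for all finite groups.

\subsection{Outline of the paper}\label{section:outline}
Section \ref{section:topology} proves the vanishing in Theorem \ref{theorem:hooks}, and Section \ref{section:betti} proves the upper bounds. Section \ref{section:schemes} reviews Hurwitz schemes and the action of Frobenius on their components. Section \ref{section:counting} contains the main point count. Section \ref{section:applications} deduces the three arithmetic theorems.

\section{Notation and conventions}\label{section:notation}
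\begin{enumerate}[(1)]
\item $G$ is a finite group, and $x^y=y^{-1}xy$. For a conjugacy class $c$ and an exponent $z$, we write $c^z=\{x^z:x\in c\}$. The prime power $q$ is always prime to $|G|$.

\item $\Conf_N$ and $\PConf_N$ are the unordered and ordered configuration spaces of $N$ points on the affine line, and $\bB_N$ is the braid group.

\item For a tuple $m$ with sum $|m|=N$, we divide $\{1,\ldots,N\}$ into consecutive blocks of sizes $m_k$, called \emph{colors}. The group $\bB_m\subset\bB_N$ is the preimage of $\bS_m\subset\bS_N$.

\item $P$ denotes a monic irreducible polynomial, and $|P|=q^{\deg P}$.

\item Estimates involving $n$ are asserted for $n_{\min}$ sufficiently large. The implied constants and $\delta>0$ may depend on $q$, $g$, and the group, but not on $n$.
\end{enumerate}

\section{Topology of ordered Hurwitz spaces}\label{section:topology}
In this section, we show that hook representations do not occur in $H_j^{\new}(X_m)$ for small $j$. Fix conjugacy classes $C_1,\ldots,C_r$ generating $G$, and assume all $m_k\ge1$.

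\subsection{Racks and homological stability}
A \emph{rack} is a set $R$ with an operation $x^y$ such that each map $x\mapsto x^y$ is a bijection and $(z^x)^y=(z^y)^{x^y}$. Its \emph{components} $R_1,\ldots,R_v$ are the orbits under these bijections. The Artin generators of $\bB_N$ act on $R^N$ by
$$(\ldots,x,y,\ldots)\mapsto(\ldots,y,x^y,\ldots).$$
Let $\CHur^R_\nu\to\Conf_{|\nu|}(\mathbb{C})$ be the covering space attached to the set of tuples that generate $R$ and have $\nu_k$ entries in $R_k$.

\begin{theorem}[{\cite[Theorems 1.4.1 and 1.4.2]{LL2}}]\label{theorem:ll}
For a finite rack $R$, there are constants $I_R,J_R$ with the following properties.
\begin{enumerate}[(a)]
\item If $\nu_k>I_Rj+J_R$, then appending any element of $R_k$ induces an isomorphism $H_j(\CHur^R_\nu,\Q)\to H_j(\CHur^R_{\nu'},\Q)$, where $\nu'$ is $\nu$ with $\nu_k$ increased by 1.
\item If $\nu_k>I_Rj+J_R$ for all $k$, then for each component $Z$ of $\CHur^R_\nu$, the map $H_j(Z,\Q)\to H_j(\PConf_{|\nu|}/\bS_\nu,\Q)$ is an isomorphism.
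\end{enumerate}
\end{theorem}

Let $T_m\subset C_1^{m_1}\times\cdots\times C_r^{m_r}$ be the $\bB_m$-set of tuples generating $G$, so that $X_m\to\PConf_{|m|}(\mathbb{C})$ is the covering space with fiber $T_m$. The disjoint union $R=\bigsqcup_kC_k$ is a rack under conjugation, with components $C_k$. A tuple meeting every component generates $R$ exactly when it generates $G$. Hence $X_m/\bS_m=\CHur^R_m$.

\subsection{Connected components}
The following lemma is due to Shusterman \cite{Shu}. We include a short proof.

\begin{lemma}\label{lemma:monodromy}
Let $y\in G^N$ generate $G$. Suppose that every conjugacy class occurring in $y$ occurs sufficiently many times in terms of $G$. Then the stabilizer of $y$ in $\bB_N$ induces every permutation that preserves the conjugacy classes of the entries. In particular, $\bS_m$ acts trivially on $\pi_0(X_m)$ when all $m_k$ are large.
\end{lemma}

\begin{proof}
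We use two standard moves. First, an entry can be carried to any position without changing its value $h$, at the cost of conjugating the entries it passes by $h^{\pm1}$. Second, a consecutive block with product 1 can be moved without changing any values. Passing such a block across another entry on the other side conjugates the block by that entry. So if the other entries generate $G$, we can conjugate the block by any element of $G$ and leave the rest alone.

Fix two strands $s,s'$ with conjugate values. It suffices to make them adjacent with equal values. The Artin generator exchanging them then fixes the new tuple, and a conjugate of it fixes $y$ and induces the transposition $(s\,s')$.

If a value $h$ occurs at least $|G|+3$ times, we can move $|G|$ copies of it, other than $s$ and $s'$, to the right end. They form a block with product 1. The remaining entries still generate $G$, since one of them is $h$ and the others were only conjugated by powers of $h$. Repeating this, we obtain $|G|$ blocks for each class. Place $s',s$ in this order immediately to the left of the blocks.

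The value of $s'$ is the conjugate of the value of $s$ by some product $h_1\cdots h_l$, where $l\le|G|$ and the $h_u$ lie in the occurring classes. Conjugate and reorder the blocks so that the first $l$ of them have values $h_1,\ldots,h_l$. Now carry $s$ through these blocks, letting the first entry of each block conjugate it and passing the other entries without changing its value. Finally, carry $s$ back next to $s'$ without changing its value.
\end{proof}

\subsection{Hook representations}
Write $m=a+b$ with $a_k\ge1$ and $b_k\ge0$. Give the last $b_k$ strands of color $k$ a new color $k'$, and call these strands \emph{odd}. Let $\bB_{a,b}\subset\bB_m$ be the subgroup preserving the new colors, and let $\sgn_b$ be the sign of the permutation of the odd strands. Define
$$h_j(a,b)=\dim H_j(\bB_{a,b},\Q[T_m]\otimes\sgn_b),\qquad h_j^0(a,b)=\dim H_j(\bB_{a,b},\sgn_b).$$
The representation of $\bS_m$ induced from $\sgn_b$ is $\Lambda^b=\boxtimes_k\Lambda^{b_k}\Q^{m_k}$. It contains the hook representation indexed by $(m_k-b_k,1^{b_k})$, and all constituents of its $k$th factor have at most $b_k+1$ rows. By Shapiro's lemma and transfer,
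\begin{equation}\label{equation:multiplicity}
\dim\Hom_{\bS_m}(\Lambda^b,H_j^{\new}(X_m))=h_j(a,b)-|\pi_0(X_m)|\,h_j^0(a,b).
\end{equation}

\begin{lemma}\label{lemma:stability}
There is a linear function $L(j)$ with positive integer coefficients such that:
\begin{enumerate}[(a)]
\item If $a_k>L(j)$, then increasing $a_k$ changes neither $h_j(a,b)$ nor $h_j^0(a,b)$.
\item If $b_k>L(j)+2$ for some $k$, then $h_j(a,b)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $h_j^0$ is $h_j$ for the trivial group, it suffices to treat $h_j$. Consider
$$R=\bigsqcup_k\big(C_k\times\{k\}\big)\ \sqcup\bigsqcup_{k:\,b_k>0}\big(C_k\times\{k'\}\times\Z/2\big).$$
To define $x^y$, conjugate the first coordinate of $x$ by that of $y$. If $x$ and $y$ have the same primed color, also add 1 to the last coordinate of $x$. This makes $R$ a rack whose components are the displayed pieces. A tuple meeting every component generates $R$ exactly when its first coordinates generate $G$. Only finitely many racks arise in this way, so we can choose $L(j)\ge I_Rj+J_R$ for all of them.

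For $y\in C_k$, put $y^\pm=(y,k',0)\pm(y,k',1)\in\Q[R]$. In this basis, the braiding preserves the superscripts. It produces a factor $-1$ exactly when a vector $y^-$ is acted on by a vector of the same color. Thus the span of the generating tuples in $\Q[R]^{\otimes N}$ splits as a $\bB_N$-module according to the number of minus signs of each color. The summand in which all superscripts are minus signs is
$$M_{a,b}=\Ind_{\bB_{a,b}}^{\bB_N}(\Q[T_m]\otimes\sgn_b).$$

Appending $(y,k)$ respects this splitting, so (a) follows from Theorem \ref{theorem:ll}(a).

For (b), we append $(y,k',0)=\frac12(y^++y^-)$ twice, starting with $b_k-2$ strands of color $k'$. By Theorem \ref{theorem:ll}(a), this is surjective on $H_j$. Projecting to $M_{a,b}$, we see that every class in $H_j(\bB_N,M_{a,b})$ comes from $\bB_{N-2}$ under $v\mapsto v\otimes y^-\otimes y^-$. The last Artin generator commutes with $\bB_{N-2}$ and acts on these vectors by $-1$. Since inner automorphisms act trivially on group homology, every such class equals its own negative.
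\end{proof}

\begin{proposition}\label{proposition:vanishing}
There are constants $I,J$ such that $\beta_j(m)=0$ whenever $\min_km_k>Ij+J$.
\end{proposition}

\begin{proof}
Suppose that all $m_k$ exceed $2L(j)+2$ and are large enough for Lemma \ref{lemma:monodromy}. We show that \eqref{equation:multiplicity} vanishes for every $b$. By Lemma \ref{lemma:stability}(b), we may assume that all $b_k\le L(j)+2$, and then all $a_k>L(j)$. Lemma \ref{lemma:monodromy} gives $|\pi_0(X_m)|=h_0(m,0)$. By Lemma \ref{lemma:stability}(a), the right side of \eqref{equation:multiplicity} is therefore unchanged when we increase $a$. So we may fix $j$ and $b$ and take all $m_k$ as large as we like.

Let $l=1+\max_kb_k$. Split each $m_k$ into $l$ parts that are as equal as possible, and call the resulting tuple $\mu$. The space $X_m/\bS_\mu$ is a Hurwitz space for the rack made of $l$ copies of each $C_k$, and all entries of $\mu$ are large. Since $\bS_\mu$ preserves each component of $X_m$, Theorem \ref{theorem:ll}(b) says that $H_j^{\new}(X_m)^{\bS_\mu}=0$.

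A partition of $m_k$ with at most $l$ rows dominates the partition into $l$ nearly equal parts. By Young's rule, every constituent of $\Lambda^b$ has a nonzero $\bS_\mu$-invariant vector. Hence none of them occurs in $H_j^{\new}(X_m)$.
\end{proof}

\section{Bounds on Betti numbers}\label{section:betti}
In this section, we bound $\beta_j(m)$ uniformly in $m$. Let $V$ be the free abelian group on two copies of $\bigsqcup_kC_k$, one even and one odd. Its rank is $D=2\sum_k|C_k|$. Let $\bB_N$ act on $V^{\otimes N}$ through the braiding
$$x\otimes y\mapsto\pm\,y\otimes x^y,$$
where the sign is negative exactly when $x$ and $y$ are both odd. Then $\Ind_{\bB_{a,b}}^{\bB_N}(\Z[T_m]\otimes\sgn_b)$ is a direct summand of $V^{\otimes N}$. By the universal coefficient theorem, for every prime $p$ we have
\begin{equation}\label{equation:modp}
h_j(a,b)\le\dim H_j(\bB_N,V_p^{\otimes N}),\qquad V_p=V\otimes\F_p,\quad N=|a|+|b|.
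\end{equation}

\subsection{Degeneration modulo $p$}
When $G$ is a $p$-group, conjugation disappears after passing to an associated graded module.

\begin{lemma}\label{lemma:degeneration}
If $G$ is a $p$-group, then $V_p^{\otimes N}$ has a finite $\bB_N$-stable filtration with associated graded module $W^{\otimes N}$. Here $W$ is a super vector space of dimension $D$ over $\F_p$, and $\bB_N$ acts through $\bS_N$ by signed permutations of the factors.
\end{lemma}

\begin{proof}
The augmentation ideal $\mathfrak{a}\subset\F_p[G]$ is nilpotent. View $V_p$ as a right $G$-module under conjugation, put $V^s=V_p\mathfrak{a}^s$, and let $W=\bigoplus_sV^s/V^{s+1}$. Give $V_p^{\otimes N}$ the tensor product filtration.

Define $\eta:V_p\to V_p\otimes\mathfrak{a}$ on basis vectors by $\eta(y)=y\otimes(y-1)$. This map is equivariant for conjugation on both factors. Filter the target by
$$E^s=\sum_{u+v=s,\ v\ge1}V^u\otimes\mathfrak{a}^v,$$
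so that $E^1$ is the whole space. Conjugation is trivial on $V^u/V^{u+1}$ and on $\mathfrak{a}^v/\mathfrak{a}^{v+1}$, and hence on $E^s/E^{s+1}$. Equivariance now gives
$$\eta(V^s)\subset E^1\mathfrak{a}^s\subset E^{s+1}.$$

Let $v\in V^{s'}$ and $w\in V^s$ each be even or odd, and write $\eta(w)=\sum w'\otimes\alpha$. The braiding sends $v\otimes w$ to
$$\pm\Big(w\otimes v+\sum w'\otimes v\alpha\Big).$$
The sum lies in filtration $s+s'+1$. So the braiding preserves the filtration and induces the signed flip on $W\otimes W$.
\end{proof}

\begin{lemma}\label{lemma:cohen}
For every $B>D$, there is a constant $A$ such that $\dim H_j(\bB_N,W^{\otimes N})\le A(N+1)^DB^j$ for all $N$ and $j$.
\end{lemma}

\begin{proof}
Up to regrading, $\bigoplus_NH_*(\bB_N,W^{\otimes N})$ is the mod $p$ homology of the free $E_2$-algebra on a wedge of $D$ spheres. By F.~Cohen's computation \cite[\S3]{Coh}, it is spanned by commutative monomials in the following generators. There are at most $2D^k$ basic Browder brackets of $k$ basis vectors of $W$. Each gives at most one generator of homological degree $kp^s-1$ for each $s\ge0$. If $p$ is odd, each also gives at most one generator of degree $kp^s-2$ for each $s\ge1$.

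The generators of degree 0 are the $D$ basis vectors, and there are at most $(N+1)^D$ monomials of length at most $N$ in them. In degree $u\ge1$, there are at most $8D^{u+2}$ generators. The number of monomials of degree $j$ in the generators of positive degree is thus at most the coefficient of $z^j$ in
$$\prod_{u\ge1}(1-z^u)^{-8D^{u+2}}.$$
This product converges at $z=1/B$, so the coefficient is $O(B^j)$.
\end{proof}

\subsection{The uniform bound}

\begin{proposition}\label{proposition:growth}
There are constants $A,B$ such that $\beta_j(m)\le AB^j$ for all $j$ and $m$. If $G$ is a $p$-group, any $B>D$ is allowed.
\end{proposition}

\begin{proof}
We have $\beta_j(m)\le\sum_{a+b=m}h_j(a,b)$. By Lemma \ref{lemma:stability}(b), at most $(L(j)+3)^r$ terms are nonzero. In each of them, Lemma \ref{lemma:stability}(a) lets us replace $a_k$ with $\min(a_k,L(j)+1)$. So we need \eqref{equation:modp} only for $N\le r(2L(j)+3)$, a bound that is linear in $j$.

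The group $\bB_N$ has a classifying space with $2^{N-1}$ cells, so the right side of \eqref{equation:modp} is at most $(2D)^N$. This proves the first claim. If $G$ is a $p$-group, choose $D<B'<B$. By Lemmas \ref{lemma:degeneration} and \ref{lemma:cohen}, $\beta_j(m)$ is at most $(B')^j$ times a polynomial in $j$, which is $O(B^j)$.
\end{proof}

\section{Hurwitz schemes}\label{section:schemes}
In this section, we identify surjections $G_S\to G$ with rational points of a Hurwitz scheme and count its Frobenius-fixed components.

\subsection{Marked covers}
Let $\Omega=\bigcup_{(e,q)=1}\Fb((t^{-1/e}))$, and let $F$ act on $\Omega$ by raising coefficients to the $q$th power. For $\Sigma\in\Conf_N(\Fb)$, let $\pi_\Sigma$ be the Galois group of the maximal prime-to-$q$ Galois extension of $\Fb(t)$ in $\Omega$ unramified outside $\Sigma\cup\{\infty\}$.

Fix a compatible system of primitive roots of unity. It determines a conjugacy class of \emph{inertia generators} in $\pi_\Sigma$ for each $x\in\Sigma$. It also determines an element $\partial\in\pi_\Sigma$, which multiplies each $t^{1/e}$ by the chosen $e$th root of unity. By Grothendieck's specialization theorem \cite[XIII]{SGA}, $\pi_\Sigma$ is a free prime-to-$q$ profinite group on inertia generators $\gamma_1,\ldots,\gamma_N$ at the points of $\Sigma$, with $\gamma_1\cdots\gamma_N=\partial$. Conjugation by $F$ gives an isomorphism $\varphi:\pi_\Sigma\to\pi_{F\Sigma}$. It sends $\partial$ to $\partial^q$, and it sends an inertia generator at $x$ to the $q$th power of one at $x^q$.

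A \emph{marked cover} is a pair $(\Sigma,\rho)$, where $\rho:\pi_\Sigma\to G$ is a surjection that kills no inertia generator at a point of $\Sigma$. Its \emph{class at $x$} is the conjugacy class of the images of the inertia generators at $x$, and its \emph{boundary monodromy} is $\rho(\partial)$. Working inside $\Omega$ amounts to marking the cover above a tangent vector at $\infty$. This marking is constructed with root stacks in \cite[\S10.2]{Cha} for small symmetric groups and in \cite[\S2]{LL1} for general $G$. We need the following standard facts, the last of which is the comparison theorem of \cite[\S7]{EVW}.

\begin{proposition}\label{proposition:scheme}
There is a finite \'etale morphism $\Hur_N\to\Conf_N$ over $\Z[1/|G|]$ with the following properties. Put $X=\Hur_N\times_{\Conf_N}\PConf_N$.
\begin{enumerate}[(a)]
\item The $\Fb$-points of $\Hur_N$ are the marked covers, and $F(\Sigma,\rho)=(F\Sigma,\rho\varphi^{-1})$. The boundary monodromy and the classes at the ordered branch points are locally constant on $X_{\Fb}$.
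\item $\Hur_N(\mathbb{C})$ is the covering space attached to the $\bB_N$-set of generating tuples of nontrivial elements of $G$.
\item For a prime $\ell\nmid q$, specialization gives $H^*(X_{\Fb},\Q_\ell)\cong H^*(X(\mathbb{C}),\Q_\ell)$. This respects the $\bS_N$-action, the map to $\PConf_N$, and the decomposition by the invariants in (a).
\end{enumerate}
\end{proposition}

Suppose $\Sigma$ is the set of roots of $S\in\mathcal{P}_n$. A marked cover $(\Sigma,\rho)$ is fixed by $F$ exactly when $F$ preserves the corresponding subfield of $\Omega$ and commutes with the action of $G$ on it. In that case $\rho(\partial)^{q-1}=1$, and the $F$-invariants of this subfield form a $G$-extension of $K$ inside $\F_q((t^{-1/(q-1)}))$. Extending constants reverses the construction. Thus the $\F_q$-points of $\Hur_N$ above $\Sigma$ are the surjections $G_S\to G$ ramified at every $P_i$. Such an extension is split completely at $\infty$ exactly when $\rho(\partial)=1$.

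\subsection{Lifting invariants}
Call a tuple $c=(c_1,\ldots,c_g)$ of nontrivial conjugacy classes \emph{$n$-admissible} if the classes generate $G$ and $c_i^{q^{n_i}}=c_i$ for all $i$. Let $N=|n|$, and let $\iota\in G$ satisfy $\iota^{q-1}=1$. Consider the components of $(\Hur_N)_{\Fb}$ with boundary monodromy $\iota$ whose multiset of classes is
\begin{equation}\label{equation:multiset}
\{c_i^{q^{-u}}:1\le i\le g,\ u\in\Z/n_i\}.
\end{equation}
Let $\kappa(c,\iota,n)$ be the number of these components fixed by $F$.

\begin{lemma}\label{lemma:components}
Suppose $c$ is $n$-admissible and $n_{\min}$ is large.
\begin{enumerate}[(a)]
\item If $H_2(G,\Z)=0$, then $\kappa(c,\iota,n)$ is 1 if $\iota=\prod_ic_i^{(q^{n_i}-1)/(q-1)}$ in $G^{\ab}$, and 0 otherwise.
\item If $q-1$ is prime to $|G|$, then $\iota=1$ and $\kappa(c,1,n)=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $C$ be the union of the classes in \eqref{equation:multiset}, and let $C/G$ be the set of these classes. Let $U$ be the group with generators $[x]$ for $x\in C$ and relations $[y]^{-1}[x][y]=[x^y]$. We use two results from \cite[Theorems 2.5 and 3.1]{Woo}, which go back to Conway-Parker, Fried-V\"olklein, and Ellenberg-Venkatesh-Westerland.
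\begin{itemize}
\item $U$ is a central extension of $G$. The natural map $U\to G\times_{G^{\ab}}\Z^{C/G}$ is surjective, and its kernel $H$ is a quotient of $H_2(G,\Z)$.
\item Suppose all entries of $\nu\in\Z^{C/G}$ are large. Then $(y_u)\mapsto\prod_u[y_u]$ is a bijection from the braid orbits of generating tuples with class multiplicities $\nu$ to the elements of $U$ of degree $\nu$.
\end{itemize}
Take $\nu$ to be the multiplicities in \eqref{equation:multiset}. Their image in $G^{\ab}$ is $w=\prod_ic_i^{(q^{n_i}-1)/(q-1)}$. So there are no components with boundary monodromy $\iota$ unless $\iota$ maps to $w$, and in that case they form an $H$-torsor preserved by $F$. This proves (a).

For (b), note that $w^{q-1}=1$, so $w=1$ and the torsor is nonempty. We compute the action of $F$ on it as in \cite{Woo}, using only that $C$ is closed under $q$th powers. The elements $[x]^{|G|}$ are central and depend only on the class of $x$. They generate a subgroup that injects into $\Z^{C/G}$. Let $\overline{U}$ be the quotient by this subgroup. It contains $H$, it is finite, and its order divides a power of $|G|$.

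Choose $\Sigma\in\Conf_N(\F_q)$. The component of $(\Sigma,\rho)$ is determined by $z(\rho)=\prod_u[\rho(\gamma_u)]\in\overline{U}$. Define $\widetilde{\rho}:\pi_\Sigma\to\overline{U}$ by $\gamma_u\mapsto[\rho(\gamma_u)]$. Then $z(\rho)=\widetilde{\rho}(\partial)$, and $\widetilde{\rho}(\gamma)=[\rho(\gamma)]$ for every inertia generator $\gamma$.

Let $s$ be the profinite exponent $q^{-1}$. Each $\varphi^{-1}(\gamma_u)$ has the form $\gamma^s$ for an inertia generator $\gamma$. With $y=\rho(\gamma)$, we get
$$[\rho\varphi^{-1}(\gamma_u)]=[y^s]=\widetilde{\rho}\varphi^{-1}(\gamma_u)\cdot[y]^{-s}[y^s].$$
The factor $[y]^{-s}[y^s]$ is central and depends only on the class of $y$. Multiplying over $u$ gives $z(\rho\varphi^{-1})=z(\rho)^s\epsilon$, where $\epsilon$ depends only on $\nu$. Hence $F(zh)=F(z)h^s$ for $h\in H$. Since $h\mapsto h^{s-1}$ is an automorphism of $H$, there is exactly one fixed point.
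\end{proof}

\section{Counting covers with prime branch divisors}\label{section:counting}
In this section, we turn Theorem \ref{theorem:hooks} into a point count. Let $Y_n$ be the set of tuples $x=(x_1,\ldots,x_g)\in\Fb^g$ whose minimal polynomials form an element $S(x)\in\mathcal{P}_n$. The map $Y_n\to\mathcal{P}_n$ is $n_1\cdots n_g$ to 1, and $|Y_n|\sim q^{|n|}$. Let $\mathcal{N}(c,\iota,n)$ be the number of pairs consisting of $x\in Y_n$ and a surjection $G_{S(x)}\to G$ with class $c_i$ at $x_i$ and boundary monodromy $\iota$. Put $c_i^*=\bigcup_uc_i^{q^u}$.

\begin{theorem}\label{theorem:count}
Let $c$ be $n$-admissible, and let $\iota^{q-1}=1$. Suppose either that $q$ is sufficiently large in terms of $G$ and $g$, or that $G$ is a $p$-group and $q>(2\sum_i|c_i^*|)^2$. Then
$$\frac{\mathcal{N}(c,\iota,n)}{|Y_n|}=\kappa(c,\iota,n)+O(e^{-\delta n_{\min}}).$$
\end{theorem}

\begin{proof}
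Index the $N=|n|$ ordered branch points by pairs $(i,u)$ with $u\in\Z/n_i$, and let $\sigma$ be the permutation $(i,u)\mapsto(i,u+1)$. Let $\Phi$ be Frobenius on $X$ followed by reindexing by $\sigma$, so that $(\Phi z)_{i,u+1}=z_{i,u}^q$ on configurations. It is the Frobenius of a twisted form of $X$ over $\F_q$. Setting $x_i=z_{i,0}$ identifies its fixed points on $\PConf_N$ with $Y_n$.

Let $Z\subset X_{\Fb}$ be the open and closed subscheme on which the class at $z_{i,u}$ is $c_i^{q^{-u}}$ and the boundary monodromy is $\iota$. By Proposition \ref{proposition:scheme}(a), $\Phi$ preserves $Z$ and has exactly $\mathcal{N}(c,\iota,n)$ fixed points on it.

Let $d_i$ be the length of the orbit of $c_i$ under $q$th powers. Color the point $(i,u)$ by $(i,u\bmod d_i)$. For each $i$, we get $d_i$ colors of size $n_i/d_i\ge n_{\min}/|G|$, and the class is constant on each color. Let $m$ be the resulting tuple of sizes. Then $Z$ corresponds under Proposition \ref{proposition:scheme} to an $\bS_m$-stable union of components of $X_m$. The number $D$ of Section \ref{section:betti} is $2\sum_i|c_i^*|$, and only finitely many lists of classes occur for given $G$ and $g$. Under either hypothesis on $q$, we may therefore assume $B<\sqrt{q}$ in Theorem \ref{theorem:hooks}.

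The trace maps of the components of $Z$ over $\PConf_N$ give a decomposition
\begin{equation}\label{equation:splitting}
H_c^{2N-j}(Z,\Q_\ell)=\big(\Q_\ell^{\pi_0(Z)}\otimes H_c^{2N-j}(\PConf_N,\Q_\ell)\big)\oplus E_j,
\end{equation}
which is stable under $\Phi$ and $\bS_m$. By Poincar\'e duality and Proposition \ref{proposition:scheme}(c), $E_j$ is isomorphic to a summand of the $\bS_m$-module $H_j^{\new}(X_m)\otimes\Q_\ell$.

By Lemma \ref{lemma:monodromy}, forgetting the ordering identifies $\pi_0(Z)$ with the set of components used to define $\kappa$, and it identifies $\Phi$ with $F$. Hence the first summand in \eqref{equation:splitting} contributes exactly $\kappa(c,\iota,n)|Y_n|$ to the Grothendieck-Lefschetz trace formula.

It remains to bound the trace of $\Phi$ on $E_j$. Since $\Phi$ normalizes $\bS_m$ in the same way as $\sigma$, it permutes the isotypic parts. Only the parts it preserves contribute to the trace. These have the form $V_\lambda\otimes M_\lambda$, where $M_\lambda$ is a multiplicity space and $V_\lambda=\boxtimes_iV_{\lambda_i}^{\boxtimes d_i}$ for partitions $\lambda_i$ of $n_i/d_i$. The representation $V_\lambda$ extends to $\prod_i(\bS_{n_i/d_i}\wr\Z/d_i)$ by permuting the tensor factors, and this group contains $\sigma$. By Schur's lemma, $\Phi$ acts as the tensor product of the action of $\sigma$ with an operator on $M_\lambda$.

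The trace of $\sigma$ on $V_\lambda$ is the product over $i$ of the traces of an $(n_i/d_i)$-cycle on $V_{\lambda_i}$. By the Murnaghan-Nakayama rule, it is $\pm1$ if all $\lambda_i$ are hooks and 0 otherwise. Since $\sigma$ has finite order, Deligne's bound shows that the eigenvalues on $M_\lambda$ have absolute value at most $q^{N-j/2}$. Thus the $E_j$ contribute at most
\begin{equation}\label{equation:error}
q^N\sum_j\beta_j(m)q^{-j/2}\le Aq^N\sum_{j\ge(n_{\min}/|G|-J)/I}\left(\frac{B}{\sqrt{q}}\right)^j=O(q^Ne^{-\delta n_{\min}}).
\end{equation}
Dividing by $|Y_n|$ finishes the proof.
\end{proof}

\section{Tame Galois groups and minimal ramification}\label{section:applications}
In this section, we deduce the arithmetic results of the introduction from Theorem \ref{theorem:count}.

\subsection{The Boston-Ellenberg heuristic}\label{section:be}
We first record the abelianization of $G_S(p)$ and the estimate behind our bound on $q$.

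\begin{lemma}\label{lemma:abelianization}
For $S\in\mathcal{P}_n$ and $p\nmid q$, we have $G_S(p)^{\ab}\cong\prod_i\Z_p/(q^{n_i}-1)$. In particular, $G_S(p)$ is a quotient of $F_g$.
\end{lemma}

\begin{proof}
The extension $\F_q((t^{-1/(q-1)}))$ of $K_\infty$ is abelian and totally ramified of degree $q-1$. Its norm group $N_\infty$ is therefore a complement to $\F_q^\times$ in $K_\infty^\times$. Since $\F_q[t]$ is a principal ideal domain, the id\`ele group of $K$ is $K^\times\times N_\infty\times\prod_P\mathcal{O}_P^\times$. Class field theory gives $G_S^{\ab}\cong\prod_i(\F_q[t]/P_i)^\times$.
\end{proof}

\begin{lemma}\label{lemma:size}
Let $Q$ be a finite $p$-group with a minimal generating set $y_1,\ldots,y_g$, where $g\ge2$, and let $c_i$ be the class of $y_i$. Then $2\sum_i|c_i^*|\le|Q|$.
\end{lemma}

\begin{proof}
In the Frattini quotient $\F_p^g$ of $Q$, the set $c_i^*$ maps to nonzero multiples of the image of $y_i$. So $|c_i^*|\le(p-1)p^{-g}|Q|$. For $g\ge2$, we have $2g(p-1)\le p^g$.
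\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:be}]
If $g=1$, then $G_S(p)\cong\Gamma$ by Lemma \ref{lemma:abelianization}. Both $A_n(\Gamma)$ and $|\Aut\Gamma|$ count the generators of this cyclic group, so the theorem holds. Assume $g\ge2$.

We claim that every surjection $G_S(p)\to\Gamma$ is an isomorphism. If $H$ is its kernel, there is an exact sequence in cohomology with coefficients in $\Q_p/\Z_p$:
$$0\to H^1(\Gamma)\to H^1(G_S(p))\to H^1(H)^\Gamma\to H^2(\Gamma).$$
The first two groups have the same finite order by Lemma \ref{lemma:abelianization}, and the last vanishes because $\Gamma$ is balanced. So $H^1(H)^\Gamma=0$. A finite $p$-group has nonzero invariants on any nonzero $p$-power torsion module, so $H^1(H)=0$ and $H=1$.

It follows that the desired probability is the average of $|\Sur(G_S,\Gamma)|$ divided by $|\Aut\Gamma|$. Since $\Gamma$ needs $g$ generators, every surjection is ramified at every $P_i$. The average is therefore $\sum_{c,\iota}\mathcal{N}(c,\iota,n)/|Y_n|$, summed over $n$-admissible $c$ and over $\iota$ with $\iota^{q-1}=1$. By Lemma \ref{lemma:size}, Theorem \ref{theorem:count} applies to each term. By Lemma \ref{lemma:components}(a), the main terms add up to $A_n(\Gamma)$.
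\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:model}]
If $g=1$, both $G_S(p)$ and $\mathcal{G}_n$ are $\Z_p/(q^{n_1}-1)$. Assume $g\ge2$, and let $G$ be a nontrivial quotient of $Q=Q_k(F_g)$. Let $M_n(G)$ be the number of tuples of classes $c$ that generate $G$ and satisfy $c_i^{q^{n_i}}=c_i$, with the trivial class now allowed.

For such a tuple, choose $y_i\in c_i$. These elements generate the $p$-group $G$, so $x_i\mapsto y_i$ defines a surjection $Q\to G$. Lemma \ref{lemma:size} for $Q$ gives $2\sum_i|c_i^*|\le|Q|<\sqrt{q}$. If $c_i$ is trivial, we may omit the $i$th prime, since the projection that forgets a coordinate of $Y_n$ has fibers of constant size. Theorem \ref{theorem:count} and Lemma \ref{lemma:components}(b) now give
$$\mathbb{E}\,|\Sur(G_S(p),G)|=M_n(G)+O(e^{-\delta n_{\min}}).$$

On the other hand, consider a surjection $F_g\to G$ sending $x_i$ into $c_i$. The images of the $a_i$ are independent and uniform in $G$. So the surjection factors through $\mathcal{G}_n$ with probability $\prod_i|c_i|^{-1}$ if all $c_i^{q^{n_i}}=c_i$, and with probability 0 otherwise. Summing over surjections gives $\mathbb{E}\,|\Sur(\mathcal{G}_n,G)|=M_n(G)$.

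Both $Q_k(G_S(p))$ and $Q_k(\mathcal{G}_n)$ take values among the finitely many isomorphism classes of quotients of $Q$. When these are ordered by size, the matrix $(|\Sur(H,G)|)_{H,G}$ is triangular with nonzero diagonal. Applying its inverse to the two vectors of moments proves the theorem.
\end{proof}

\subsection{The Boston-Markin conjecture}\label{section:bm}

\begin{proof}[Proof of Theorem \ref{theorem:bm}]
Each isomorphism class of $G$-extensions corresponds to $|G/Z(G)|$ surjections, so we may count surjections. Let $\kappa=\kappa(c,1,n)$. Since $\mathcal{E}(n)$ is nonempty, some component has a rational point, and $\kappa\ge1$. By Theorem \ref{theorem:count}, the number of surjections ramified at exactly $g$ primes is
$$\frac{\mathcal{N}(c,1,n)}{n_1\cdots n_g}\sim\frac{\kappa q^N}{n_1\cdots n_g}.$$

To count all of them, use the notation from the proof of Theorem \ref{theorem:count}. Here $d_i=1$ and $m=n$, the ordinary Frobenius preserves $Z$, and we want the $\F_q$-points of $Z/\bS_n$. Take $\bS_n$-invariants in \eqref{equation:splitting}. The trivial representation is a hook representation, so \eqref{equation:error} again bounds the contribution of the $E_j$. The count is therefore
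$$\kappa\,|(\PConf_N/\bS_n)(\F_q)|+O(q^Ne^{-\delta n_{\min}}).$$

The $\F_q$-points of $\PConf_N/\bS_n$ are the tuples of pairwise coprime squarefree monic polynomials of degrees $n_i$. Their generating function is $E(u)\prod_i(1-qu_i)^{-1}$, where
$$E(u)=\prod_P\Big(1+\sum_iu_i^{\deg P}\Big)\prod_i\big(1-u_i^{\deg P}\big).$$
This product converges absolutely when all $|u_i|<q^{-1/2}$. Hence the number of tuples is asymptotic to $E(q^{-1},\ldots,q^{-1})\,q^N$ as $n_{\min}\to\infty$. Dividing the two counts gives the theorem.
\end{proof}

\end{document}
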